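\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}

\title{A Hilbert basis theorem for tensors over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ring of functions on a space of tensors over a finite ring is noetherian up to change of basis: submodules of finitely generated equivariant modules are finitely generated. The order of the tensors, the characteristic, and the noetherian coefficient ring are arbitrary. The Lannes--Schwartz artinian conjecture and the tensor restriction theorem of Blatter--Draisma--Rupniewski are special cases. We deduce bounds of Stillman type for module-valued invariants of the rational points of a variety. The main step is a well-quasi-ordering theorem for tensors with an ordered basis. Its analogue over algebraically closed fields strengthens Draisma's topological noetherianity theorem.
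\end{abstract}

\maketitle

\section{Introduction}

Stillman's conjecture, proved by Ananyan and Hochster \cite{AH}, bounds the projective dimension of an ideal in terms of the number and degrees of its generators. Erman, Sam, and Snowden \cite{ESS1} showed that many other invariants are bounded in the same way, using that the space of tuples of forms is noetherian up to change of coordinates \cite{Dr}. This noetherianity is only topological. It controls closed sets, and through them numerical invariants. One would like a true Hilbert basis theorem, which controls equivariant \emph{modules} over the ring of functions on this space.

We prove such a theorem, in all degrees, for functions on the points of the space over a finite field, and more generally over any finite ring. The parallel question for regular functions in characteristic~$0$, which is the noetherianity problem for twisted commutative algebras, is not settled here (see \S\ref{ss:tca}).

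\subsection{Linear invariants}

Fix a finite ring $R$ and a commutative noetherian ring $\bk$. A {\bf space} is a finitely generated free right $R$-module. A {\bf polynomial functor} is a contravariant functor $P$ from spaces to finite abelian groups with the following property: there is a $d$ such that for all $V$, $W$ and $y \in P(W)$, the map $\Hom(V,W) \to P(V)$ given by $f \mapsto f^*y$ has degree $\le d$ in the sense of \S\ref{ss:setup}. For example, when $R$ is commutative, $P(V)$ could consist of the tuples of homogeneous forms on $V$ of degrees $d_1,\ldots,d_r$, or of the $d$-linear forms on $V$.

A {\bf tensor} is a pair $(V,x)$ with $x \in P(V)$. Tensors form a category $\cT_P$, in which a morphism $(V,x) \to (W,y)$ is a linear map $f \colon V \to W$ with $f^*y=x$. Let $\cI_P$ be the subcategory in which $f$ is required to be a split injection. A {\bf module} over either category is a covariant functor from it to $\bk$-modules. The basic example is
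\[
F_m(V,x)=\bk[V^m],
\]
the free $\bk$-module on the set of $m$-tuples of vectors.

A {\bf linear invariant} is an $\cI_P$-module that is a subquotient of a finite direct sum of $F_m$'s. Suppose, for instance, that $x$ is a tuple of forms with zero set $X \subset V$. The free modules on the points of $X$ and on the lines in $X$ are linear invariants, as are the kernel and cokernel of the incidence map between them. So are the homology groups of the poset of linear subspaces of $X$. Our first theorem says that all such invariants exhibit Stillman uniformity.

\begin{theorem} \label{thm:bounded}
Let $R$ be a finite field and let $M$ be a linear invariant.
\begin{enumerate}[\rm (a)]
\item There is a $B$ such that, for every tensor $(V,x)$, the natural map
\[
\varinjlim_{W \subset V,\ \dim W \le B} M(W,x|_W) \longrightarrow M(V,x)
\]
is an isomorphism.
\item If $\bk=\bZ$, then one positive integer kills the torsion subgroups of all the $M(V,x)$.
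\end{enumerate}
\end{theorem}

The bounds depend neither on the number of variables nor on $x$, and no smoothness or strength hypothesis is placed on $x$.

\subsection{The category of tensors}

Theorem~\ref{thm:bounded} is a consequence of our main result.

\begin{theorem} \label{thm:noeth}
Let $R$ be a finite ring and $P$ a polynomial functor. Every submodule of a finitely generated $\cT_P$-module is finitely generated. The same holds for $\cI_P$-modules.
\end{theorem}

To see this as a Hilbert basis theorem, let $\cO_P(V)$ be the ring of all functions $P(V) \to \bk$. This is an algebra in the category of covariant functors on spaces, and $M \mapsto \bigoplus_x M(-,x)$ identifies $\cT_P$-modules with $\cO_P$-modules. The theorem says that $\cO_P$ is noetherian. When $R=\bk=\bF_q$ and $P$ is a sum of symmetric powers, $\cO_P$ is the coordinate ring of the parameter space in \cite{ESS1} modulo the equations $t^q=t$.

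We deduce Theorem~\ref{thm:noeth} from a combinatorial statement. Write $\epsilon_j$ for the standard basis vectors of $R^n$ and $v(j)$ for the coordinates of a vector $v$. A linear map $f \colon R^n \to R^{n'}$, with columns $u_j=f(\epsilon_j)$, is {\bf echelon} with {\bf pivots} $p_1<\cdots<p_n$ if
\[
u_j(l)=0 \text{ for } l<p_j, \qquad u_j(p_{j'})=\delta_{j,j'} \text{ for all } j,j'.
\]
Echelon maps are split injections, and are closed under composition. Fix a finite alphabet $\Sigma$. Given words $\sigma \in \Sigma^n$ and $\sigma' \in \Sigma^{n'}$, we say that $f$ is {\bf labeled} if $\sigma'(p_j)=\sigma(j)$ for all $j$. For $x \in P(R^n)$ and $x' \in P(R^{n'})$, write $(\sigma,x) \le (\sigma',x')$ if $f^*x'=x$ for some labeled echelon map $f$.

\begin{theorem} \label{thm:wqo}
The relation $\le$ is a well-quasi-order: in any infinite sequence of pairs $(\sigma_i,x_i)$ there are $i<i'$ with $(\sigma_i,x_i) \le (\sigma_{i'},x_{i'})$.
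\end{theorem}

Here is the idea of the proof. We show that almost every term of the sequence maps to the ultraproduct of the sequence. We place the pivots as far to the left as the labels allow, so that by Higman's lemma they all lie in one well-ordered set. On any tail of the ultraproduct, one part of the tensor is a function of tensors of lower degree, and the rest can be given any value by changing the columns of $f$. As the relevant tails are well-ordered, finitely many tensors of lower degree suffice for all of them, and we conclude by induction on the degree. Finally, echelon maps preserve the lexicographic order, which allows a Gr\"obner argument for Theorem~\ref{thm:noeth}.

\subsection{Infinite fields}

The method also improves the topological result on which \cite{ESS1} rests. Let $K$ be an algebraically closed field, and let $P(V)$ be the affine space of $r$-tuples of polynomials of degree $\le d$ on $V^t$. A {\bf closed family} $Z$ assigns to each word $\sigma \in \Sigma^n$ a Zariski closed set $Z(\sigma) \subset P(K^n)$, so that $f^*Z(\sigma') \subset Z(\sigma)$ for every labeled echelon map $f$.

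\begin{theorem} \label{thm:infinite}
Closed families satisfy the descending chain condition.
\end{theorem}

For this $P$, Draisma's theorem is the same assertion for families that have no labels and are stable under \emph{all} linear maps.

\subsection{Earlier work}

Two special cases of Theorem~\ref{thm:noeth} are well known. The case $P=0$ contains the Lannes--Schwartz artinian conjecture, and was proved by Putman--Sam \cite{PS} and Sam--Snowden \cite{SS}. Putman and Sam also treat nondegenerate symplectic forms. The case of submodules of $F_0$, that is, ideals of $\cO_P$, over a finite field is the tensor restriction theorem of Blatter, Draisma, and Rupniewski \cite{BDR}. As far as we know, Theorem~\ref{thm:noeth} is new for modules as soon as the forms have degree~$3$, and over general finite rings it is new even for ideals.

These two results do not combine formally. A Gr\"obner argument needs maps that preserve an order, and the maps produced in \cite{BDR} need not. On the other hand, order-preserving coordinate inclusions are too few, since the adjacency forms of cycles form an infinite antichain for them. Theorem~\ref{thm:wqo} shows that echelon maps are enough.

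The Gr\"obner argument in \S\ref{ss:noeth} is that of \cite{PS,SS}, and echelon maps are a version of the adapted maps of \cite{PS}. The use of an ultraproduct follows \cite{ESS2}. Proposition~\ref{prop:adjust} is a qualitative relative of the theorems of Green--Tao \cite{GT} and Kaufman--Lovett \cite{KL} on polynomials of high rank. We prove it from Ramsey's theorem, which is why it applies over any finite ring.

\subsection{Outline}

Section~\ref{s:poly} concerns polynomial maps to finite groups. Theorems~\ref{thm:bounded}--\ref{thm:wqo} are proved in \S\ref{s:thms}, and \S\ref{s:examples} gives applications. Theorem~\ref{thm:infinite} is proved in \S\ref{s:comments}, where we also discuss the limits of these results.

\section{Polynomial maps to finite groups} \label{s:poly}

\subsection{Setup} \label{ss:setup}

Let $\phi \colon A \to G$ be a function between abelian groups. For $b \in A$, put $(\Delta_b\phi)(a)=\phi(a+b)-\phi(a)$. We say that $\phi$ has {\bf degree $\le e$} if it is killed by every product of $e+1$ such operators, and that it is {\bf polynomial} if this holds for some $e$. The condition is preserved by composing with an affine map on either side, and $\Delta_b$ lowers the bound by one. For $a,u_1,u_2,\ldots \in A$ and a finite set $I$ of indices, we have
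\begin{equation} \label{eq:newton}
\phi\Big(a+\sum_{j \in I} u_j\Big)=\sum_{J \subset I} (\Delta_J\phi)(a), \qquad \text{where } \Delta_J=\prod_{j \in J} \Delta_{u_j}.
\end{equation}
If $\phi$ has degree $\le e$, only the terms with $|J| \le e$ contribute.

Let $P$ be a polynomial functor with degree bound $d$. For $x \in P(V)$, define
\[
x^\flat \colon V^d=\Hom(R^d,V) \to P(R^d), \qquad a \mapsto a^*x.
\]
This is a map of degree $\le d$ to a finite group that does not depend on $V$.

\begin{lemma} \label{lem:flat}
Let $f \colon V \to W$ be linear, $x \in P(V)$, and $y \in P(W)$. If $y^\flat(fv)=x^\flat(v)$ for all $v \in V^d$, then $f^*y=x$.
\end{lemma}

\begin{proof}
The element $z=f^*y-x$ has $z^\flat=0$. Write the identity of $V=R^n$ as the sum of the $n$ coordinate projections, and apply \eqref{eq:newton} to the map $g \mapsto g^*z$. This expresses $z$ as an integer combination of elements $\pi^*z$, where $\pi$ is a projection onto at most $d$ coordinates. Each such $\pi$ factors through $R^d$, so $\pi^*z=0$.
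\end{proof}

\subsection{Adjusting the value of a polynomial map}

The following is a standard substitute for the Chevalley--Warning theorem.

\begin{lemma} \label{lem:ramsey}
Let $\psi \colon A \to G$ be a polynomial map with $G$ finite, and let $a,u_1,u_2,\ldots \in A$. There is a non-empty finite set $I$ with $\psi(a+\sum_{j \in I} u_j)=\psi(a)$.
\end{lemma}

\begin{proof}
Say $\psi$ has degree $\le e$. By Ramsey's theorem, after passing to a subsequence we may assume that $(\Delta_J\psi)(a)=c_{|J|}$ depends only on $|J|$, for $1 \le |J| \le e$. Take $I$ of size $e!\,|G|$. By \eqref{eq:newton}, the difference between the two sides is $\sum_{s=1}^e \binom{|I|}{s} c_s$. Each of these binomial coefficients is divisible by $|G|$.
\end{proof}

In the next result, one should think of $\cL$ as the maps of lower degree than $\phi$.

\begin{proposition} \label{prop:adjust}
Let $\phi \colon A \to G$ be a polynomial map with $G$ finite. Let $\cL$ be a collection of polynomial maps from $A$ to finite abelian groups. Assume that $\cL$ contains every $\Delta_b\phi$, and is closed under translation $\theta \mapsto \theta(b+-)$ and under forming pairs $(\theta,\theta')$. Then there is a subgroup $H \subset G$ with the following properties.
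\begin{enumerate}[\rm (a)]
\item For some $\theta \in \cL$, the class of $\phi(a)$ in $G/H$ depends only on $\theta(a)$.
\item For every $\theta \in \cL$, $a \in A$, and $h \in H$, there is an $a' \in A$ with $\theta(a')=\theta(a)$ and $\phi(a')=\phi(a)+h$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\theta \in \cL$, let $D(\theta)$ be the set of differences $\phi(u')-\phi(u)$ with $\theta(u)=\theta(u')$. We have $D((\theta,\theta')) \subset D(\theta) \cap D(\theta')$. Since $G$ is finite, one of these sets, say $D$, is contained in all the others. Let $H$ be the subgroup generated by $D$. Then (a) holds.

Every element of $H$ is a sum of elements of $D$, so it suffices to prove (b) for $h \in D$. We choose pairs $(u_n,u'_n)$ recursively, so that $\phi(u'_n)-\phi(u_n)=h$ and
\[
\theta(b+u_n)=\theta(b+u'_n), \qquad (\Delta_b\phi)(u_n)=(\Delta_b\phi)(u'_n)
\]
for every $b$ of the form $a+\sum_{j \in I} u_j$ with $I \subset \{1,\ldots,n-1\}$. This is possible because the finitely many maps $\theta(b+-)$ and $\Delta_b\phi$ together form one element of $\cL$. For each such $b$ it follows that
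\[
\phi(b+u'_n)-\phi(b+u_n)=h.
\]
By Lemma~\ref{lem:ramsey}, there is a non-empty finite $I$ such that $(\theta,\phi)$ has the same value at $a+\sum_{j \in I} u_j$ as at $a$. Let $n$ be the largest element of $I$. Replacing the summand $u_n$ by $u'_n$ leaves the value of $\theta$ unchanged and adds $h$ to the value of $\phi$.
\end{proof}

\section{Theorems about $\cT_P$} \label{s:thms}

\subsection{Notation} \label{ss:notation}

We use the standard facts about well-quasi-orders. A finite product of them is again one. Every infinite sequence has an infinite non-decreasing subsequence. Every subset $S$ has a finite subset $S_0$ such that each element of $S$ dominates an element of $S_0$. Finally, Higman's lemma \cite{Hi} states that the words in a finite alphabet are well-quasi-ordered by the (not necessarily consecutive) subword relation.

Fix a sequence of words $\sigma_i \in \Sigma^{n_i}$, and put $V_i=R^{n_i}$ and $[n]=\{1,\ldots,n\}$. Fix a non-principal ultrafilter on the set of indices $i$; the phrase ``almost all'' refers to it. Let $N$ be the ultraproduct of the ordered sets $[n_i]$, let $\sigma \colon N \to \Sigma$ be the induced labeling, and let $\bV$ be the ultraproduct of the $V_i$. For each element $\alpha$ of an ultraproduct that we use, we fix a representing sequence $\alpha^{(i)}$. A vector $v \in \bV$ has a coordinate $v(\alpha) \in R$ at each $\alpha \in N$. We write $\bV_{\ge \alpha}$ for the group of vectors whose coordinates before $\alpha$ vanish.

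A {\bf form} of degree $\le e$ is a map $\psi \colon \bV^t \to G$ to a finite abelian group that is given by a sequence of maps $\psi^{(i)} \colon V_i^t \to G$ of degree $\le e$. A linear map $f \colon V_i \to \bV$ {\bf preserves} $\psi$ if $\psi(fv)=\psi^{(i)}(v)$ for all $v \in V_i^t$. Labeled echelon maps $V_i \to \bV$ are defined as before, with pivots in $N$.

\subsection{Leftmost positions}

Suppose a non-empty finite word $\tau$ is a subword of $\sigma$. Choosing each letter in turn at the first available position gives the {\bf leftmost} embedding of $\tau$. The first available position exists, since a non-empty ultraproduct of subsets of the $[n_i]$ has a least element. Let $g(\tau) \in N$ be the last position used, and let $\Omega \subset N$ be the set of all the $g(\tau)$.

\begin{lemma} \label{lem:omega}
The set $\Omega$ is well-ordered.
\end{lemma}

\begin{proof}
If $\tau$ is a subword of $\tau'$ then $g(\tau) \le g(\tau')$. So an infinite strictly decreasing sequence in $\Omega$ would contradict Higman's lemma.
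\end{proof}

Let $\Omega_0 \subset \Omega$ be finite. An echelon map $V_i \to \bV$ is {\bf anchored} at $\Omega_0$ if it is labeled, all of its pivots $p_j$ lie in $\Omega$, and $p_{\gamma^{(i)}}=\gamma$ for every $\gamma \in \Omega_0$.

\begin{lemma} \label{lem:anchor}
For almost all $i$, there is an echelon map $V_i \to \bV$ anchored at $\Omega_0$.
\end{lemma}

\begin{proof}
We first make a general observation about a sequence $(q_i)$ in a well-quasi-order. Let $D$ be the set of $q$ such that $q \le q_{i'}$ for almost all $i'$. The complement of $D$ is the upward closure of finitely many elements, and each of them lies below almost no $q_i$. Therefore $q_i \in D$ for almost all $i$.

Write $\Omega_0=\{\gamma_1<\cdots<\gamma_r\}$. For almost all $i$, the positions $\gamma_a^{(i)}$ are in the same order and have the same labels as the $\gamma_a$. They cut the rest of $\sigma_i$ into $r+1$ words, and the $\gamma_a$ cut the rest of $N$ into $r+1$ intervals. Apply the observation to these $(r+1)$-tuples of words. We find that, for almost all $i$, each of the words embeds in the corresponding interval.

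Take the leftmost embedding in each interval, and send $\gamma_a^{(i)}$ to $\gamma_a$. All positions used lie in $\Omega$, because the leftmost embedding of $\tau'$ after the position $g(\tau)$ ends at $g(\tau\tau')$. The coordinate inclusion with these pivots is the desired map.
\end{proof}

\subsection{Mapping to the ultraproduct}

We now come to the key step.

\begin{proposition} \label{prop:embed}
Suppose we are given finitely many forms and a finite set $\Omega_0 \subset \Omega$. Then for almost all $i$ there is an echelon map $V_i \to \bV$ that is anchored at $\Omega_0$ and preserves these forms.
\end{proposition}

\begin{proof}
Adding dummy variables and taking the product of the target groups, we may assume that there is a single form $\psi \colon \bV^t \to G$, of degree $\le e$. We use induction on $e$. If $e=0$ then $\psi$ is constant and Lemma~\ref{lem:anchor} applies. Suppose $e \ge 1$.

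\emph{Step 1: the equations.} View $v \in (R^s)^t$ as a word with letters $v(1),\ldots,v(s) \in R^t$. For $u \in \bV$ we then have a tuple $u\,v(j) \in \bV^t$. Let $G_s$ be the finite group of functions $(R^s)^t \to G$, and define $\phi_s \colon \bV^s \to G_s$ by
\[
\phi_s(u_1,\ldots,u_s)(v)=\sum_{I \subset [s]} (-1)^{s-|I|}\, \psi\Big(\sum_{j \in I} u_j v(j)\Big).
\]
This is a form of degree $\le e$. It is identically zero for $s>e$, and it vanishes whenever some $u_j$ is zero.

Let $f \colon V_i \to \bV$ have columns $u_j$. For $J \subset [n_i]$, write $u_J$ for the tuple $(u_j)_{j \in J}$, and define $\epsilon_J$ and $p_J$ similarly. By \eqref{eq:newton}, we have $\psi(fv)=\sum_J \phi_{|J|}(u_J)(v|_J)$, and there is an analogous formula for $\psi^{(i)}(v)$ with $\epsilon_J$ in place of $u_J$. The terms with $J=\emptyset$ agree for almost all $i$. So $f$ preserves $\psi$ as soon as
\begin{equation} \label{eq:goal}
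\phi_{|J|}(u_J)=\phi_{|J|}^{(i)}(\epsilon_J) \qquad \text{for all $J$ with $1 \le |J| \le e$.}
\end{equation}

\emph{Step 2: the auxiliary forms.} Call a map on $\bV^s$ {\bf small} if it is a finite tuple, each entry of which is either a form of degree $\le e-1$ or a function $u \mapsto u_a(\gamma)+c$ with $\gamma \in \Omega$ and $c \in R$. For $1 \le s \le e$ and $\beta \in \Omega^s$, put
\[
A_\beta=\bV_{\ge \beta_1} \times \cdots \times \bV_{\ge \beta_s}.
\]
The restrictions of $\phi_s$ and of the small maps to $A_\beta$ satisfy the hypotheses of Proposition~\ref{prop:adjust}. Let $H(\beta) \subset G_s$ be the resulting subgroup.

By Lemma~\ref{lem:omega}, the set $\Omega^s$ is well-quasi-ordered, and $G_s$ has finitely many subgroups. We can thus choose finitely many elements of $\Omega^s$, which we call {\bf corners}, such that every $\beta$ dominates a corner $\alpha$ with $H(\alpha)=H(\beta)$. For each corner $\alpha$, Proposition~\ref{prop:adjust}(a) gives a small map $\theta_\alpha$ and a function $\Gamma_\alpha$ between finite sets such that
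\begin{equation} \label{eq:witness}
\phi_s \equiv \Gamma_\alpha \circ \theta_\alpha \pmod{H(\alpha)} \qquad \text{on } A_\alpha.
\end{equation}
By \L o\'s's theorem, for almost all $i$ the same identity holds for $\phi_s^{(i)}$ and $\theta_\alpha^{(i)}$ on the product of the tails of $V_i$ that begin at $\alpha_1^{(i)},\ldots,\alpha_s^{(i)}$.

Let $\Theta$ be the finite set of forms of degree $\le e-1$ that occur in the $\theta_\alpha$. Enlarge $\Omega_0$ so that it contains the entries of all corners and all positions $\gamma$ that occur in the $\theta_\alpha$. By induction, for almost all $i$ there is an echelon map $f \colon V_i \to \bV$ that is anchored at $\Omega_0$ and preserves $\Theta$. Fix such an $i$, for which the identities above also hold.

\emph{Step 3: for any such $f$, equation \eqref{eq:goal} holds modulo $H(p_J)$.} Choose a corner $\alpha \le p_J$ with $H(\alpha)=H(p_J)$. Since $f$ is echelon, $u_J$ lies in $A_{p_J} \subset A_\alpha$. Let $j$ be the $a$th element of $J$. Since $f$ is anchored, the inequality $p_j \ge \alpha_a$ implies $j \ge \alpha_a^{(i)}$. Thus \eqref{eq:witness} applies to $u_J$, and its counterpart in $V_i$ applies to $\epsilon_J$.

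It remains to see that $\theta_\alpha(u_J)=\theta_\alpha^{(i)}(\epsilon_J)$. For the entries in $\Theta$, this holds because $f$ preserves them. For the other entries, the position $\gamma$ is the pivot of the column $\gamma^{(i)}$, so that $u_j(\gamma)=\epsilon_j(\gamma^{(i)})$.

\emph{Step 4: correcting $f$.} List the sets $J$ in \eqref{eq:goal} in order of non-increasing size, and treat them in turn. To treat $J$, hold the columns outside $J$ fixed, and regard the following as functions of $u_J$:
\begin{enumerate}[(i)]
\item the coordinates of the vectors $u_j$, for $j \in J$, at all of the pivots;
\item the values $\theta(fv)$, for all $\theta \in \Theta$ and all tuples $v$ of vectors in $V_i$;
\item the values $\phi_{|J'|}(u_{J'})$, for all $J' \not\subset J$ with $|J'| \le e$.
\end{enumerate}
Together they form a small map. This is clear for (i) and (ii), as $V_i$ is finite and the pivots lie in $\Omega$. For (iii), choose $j' \in J' \setminus J$. Since $\phi_{|J'|}$ vanishes when the column $u_{j'}$ is replaced by zero, the function in question is obtained from a difference $\Delta_b\phi_{|J'|}$ by an affine substitution. It therefore has degree $\le e-1$.

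By Step~3 and Proposition~\ref{prop:adjust}(b), we can replace $u_J$ by another element of $A_{p_J}$ so that \eqref{eq:goal} holds for $J$, without changing (i), (ii), or (iii). The new map is echelon with the same pivots by (i), and it preserves $\Theta$ by (ii). So Step~3 applies to it as well. No set treated earlier is contained in $J$, so the equations already achieved still hold by (iii). After all the sets have been treated, $f$ preserves $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wqo}]
Given a sequence $(\sigma_i,x_i)$, the maps $x_i^\flat$ define a form. By Proposition~\ref{prop:embed}, for some $i$ there is a labeled echelon map $f \colon V_i \to \bV$ preserving it. Represent the columns of $f$ by sequences, to obtain linear maps $f_{i'} \colon V_i \to V_{i'}$. As $V_i$ is finite, only finitely many conditions are involved. So for almost all $i'$, and in particular for some $i'>i$, the map $f_{i'}$ is labeled echelon and satisfies $x_{i'}^\flat(f_{i'}v)=x_i^\flat(v)$ for all $v$. By Lemma~\ref{lem:flat}, we have $f_{i'}^*x_{i'}=x_i$.
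\end{proof}

\subsection{Tensors with marked vectors}

Fix $m$. Let $Q$ be the set of triples $(n,x,w)$ with $x \in P(R^n)$ and $w \in (R^n)^m$. Write $(n,x,w) \le (n',x',w')$ if there is an echelon map $f$ with $f^*x'=x$ and $fw=w'$.

\begin{proposition} \label{prop:marked}
The set $Q$ is well-quasi-ordered.
\end{proposition}

\begin{proof}
View $w$ as a word of length $n$ in the alphabet $R^m$. Given a sequence in $Q$, we may assume that all the words contain the same letters $c_1,\ldots,c_r$, and that these first appear in this order.

For one triple, let $s_a$ be the first position of the letter $c_a$. Let $b_a \in R^n$ be the sum of the $\epsilon_j$ over all positions $j$ of that letter, so that $w=\sum_a b_ac_a$. Call the positions other than $s_1,\ldots,s_r$ \emph{ordinary}, and let $V^\circ$ be the span of the corresponding basis vectors. The $b_a$ are a basis of a complement of $V^\circ$. So $x$ becomes an element of $P'(V^\circ)$, where $P'$ is the polynomial functor $V \mapsto P(V \oplus R^r)$. Label each ordinary position $j$ by its letter together with the number of indices $a$ for which $s_a<j$.

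Theorem~\ref{thm:wqo}, applied to $P'$, gives two triples in the sequence, an earlier unprimed one and a later primed one, and a labeled echelon map $V^\circ \to V'^\circ$ that pulls $x'$ back to $x$. Extend it to $f \colon R^n \to R^{n'}$ by $f(b_a)=b'_a$. Then $f^*x'=x$ and $fw=w'$.

We check that $f$ is echelon. Put $p_{s_a}=s'_a$. By the choice of labels, the extended sequence $(p_j)$ is increasing and preserves letters. The ordinary columns lie in $V'^\circ$, so they satisfy the echelon conditions. Let $B_a$ be the set of ordinary positions with letter $c_a$; all of them come after $s_a$. The remaining columns are
\[
u_{s_a}=b'_a-\sum_{j \in B_a} u_j.
\]
This vector vanishes before $s'_a$. The coordinate of $b'_a$ at $p_l$ is $1$ if $l \in B_a \cup \{s_a\}$ and $0$ otherwise. So the coordinate of $u_{s_a}$ at $p_l$ is $\delta_{l,s_a}$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:noeth}} \label{ss:noeth}

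For either category, a finitely generated module is a quotient of a finite direct sum of principal projective modules $\bk[\Hom((R^m,x_0),-)]$, and each of these is a submodule of some $F_m$. It therefore suffices to show that $F_m$ is a noetherian $\cI_P$-module.

Order the alphabet $R^m$ arbitrarily, and order $(R^n)^m$ lexicographically. Echelon maps preserve this order. Indeed, if two words first differ at position $j$, then their images first differ at position $p_j$, where they have the same two letters.

Let $M \subset F_m$ be a submodule, and let $q=(n,x,w) \in Q$. Define $L_M(q) \subset \bk$ to be the ideal formed by the coefficients of $w$ in those elements of $M(R^n,x)$ that involve no word greater than $w$. By the previous paragraph, $q \le q'$ implies $L_M(q) \subset L_M(q')$. If $M \subset M'$ and $L_M=L_{M'}$, then cancelling leading terms shows that $M=M'$.

Suppose that $M_1 \subsetneq M_2 \subsetneq \cdots$ is an infinite chain of submodules. Choose $q_i \in Q$ with $L_{M_i}(q_i) \subsetneq L_{M_{i+1}}(q_i)$. By Proposition~\ref{prop:marked}, there is a non-decreasing subsequence $q_{i_1} \le q_{i_2} \le \cdots$. The ideals $L_{M_{i_a}}(q_{i_a})$ then form a strictly increasing chain in $\bk$, which is impossible. \qed

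\subsection{Proof of Theorem~\ref{thm:bounded}}

We have just shown that $F_m$ is noetherian. So $M$ is finitely generated, and by Theorem~\ref{thm:noeth} it is the cokernel of a map between finite sums of principal projective $\cI_P$-modules. Let $B$ bound the dimensions of the tensors that index these projectives. Statement (a) holds for each of them, because the subspaces of dimension $\le B$ that contain the image of a given embedding have a least element. Colimits are right exact, so (a) holds for $M$.

For (b), the torsion subgroups of the $M(V,x)$ form a submodule of $M$. It is finitely generated, and any integer that kills its generators kills all of it. \qed

\section{Examples of linear invariants} \label{s:examples}

In this section $R=\bF_q$. In \S\ref{ss:fano} and \S\ref{ss:extend} we fix $r$ and $d$, and take $P(V)$ to be the group of $r$-tuples of polynomial functions on $V$ of degree $\le d$. We write $X \subset V$ for the set of common zeros of $x \in P(V)$.

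\subsection{Linear subspaces in a variety} \label{ss:fano}

In \cite[\S 4.1]{ESS1}, topological noetherianity is used to bound the number of rigid linear subspaces of a given codimension in a variety. Theorem~\ref{thm:bounded} controls the way the linear subspaces fit together. Let $\Gr_a(X)$ be the set of $a$-dimensional linear subspaces of $V$ contained in $X$.

\begin{proposition}
Fix $a<b$. There is a positive integer $B$, depending only on $q,r,d,a,b$, such that every non-zero elementary divisor of the incidence matrix between $\Gr_a(X)$ and $\Gr_b(X)$ divides $B$. In particular, this matrix has the same rank over $\bF_\ell$ as over $\mathbf{Q}$ for every prime $\ell \nmid B$.
\end{proposition}

\begin{proof}
The module $\bZ[\Gr_a(X)]$ is a quotient of the submodule of $F_a$ spanned by the bases of the members of $\Gr_a(X)$. The incidence map $\bZ[\Gr_b(X)] \to \bZ[\Gr_a(X)]$ commutes with the morphisms of $\cI_P$. So its cokernel is a linear invariant, and Theorem~\ref{thm:bounded}(b) applies.
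\end{proof}

\begin{proposition}
Fix $i$, and let $\Pi(X)$ be the poset of non-zero linear subspaces contained in $X$. There is a positive integer $B$, depending only on $q,r,d,i$, such that $\mathrm{H}_i(\Pi(X),\bZ)$ is the colimit of the groups $\mathrm{H}_i(\Pi(X \cap W),\bZ)$ over the subspaces $W$ of dimension $\le B$, and its torsion is killed by $B$.
\end{proposition}

\begin{proof}
Consider the simplicial complex whose faces are the sets of non-zero vectors with span contained in $X$. By Quillen's fiber lemma, passing to the span is a homotopy equivalence from this complex to $\Pi(X)$. Its group of ordered $i$-chains is a submodule of $F_{i+1}$, so its homology groups are linear invariants.
\end{proof}

\subsection{Extending polynomial functions} \label{ss:extend}

Kazhdan and Ziegler \cite{KZ} showed that, for varieties of high rank and under assumptions on the field, one can test on very small subspaces whether a function on $X$ extends to a polynomial of given degree. If one allows subspaces of some larger but bounded dimension, no assumptions are needed.

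\begin{proposition} \label{prop:extend}
Fix $a$. There is a $B$, depending only on $q,r,d,a$, with the following property. A function $g \colon X \to \bF_q$ extends to a polynomial of degree $\le a$ on $V$ if and only if $g|_{X \cap W}$ extends to such a polynomial on $W$ for every subspace $W$ of dimension $\le B$.
\end{proposition}

\begin{proof}
Take $\bk=\bF_q$. Let $M(V,x)$ consist of the sums $\sum_{v \in X} c_v[v]$ such that $\sum c_vh(v)=0$ for every polynomial $h$ of degree $\le a$. This is a submodule of $F_1$, and $g$ extends if and only if it annihilates $M(V,x)$. By Theorem~\ref{thm:bounded}(a), the space $M(V,x)$ is the sum of the $M(W,x|_W)$ with $\dim W \le B$.
\end{proof}

\subsection{Homology of finite groups}

The tensor $x$ need not be a system of equations. In the next example it is a cocycle.

\begin{proposition}
Fix a finite abelian $p$-group $C$ and an integer $i$. There is a $B$ such that, for every $n$ and every central extension $G$ of $\bF_p^n$ by $C$, the group $\mathrm{H}_i(G,\bk)$ is generated by classes coming from subgroups of order $\le B$.
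\end{proposition}

\begin{proof}
For $n \ge 2$, the group $\mathrm{H}^2(\bF_p^n,C)$ is generated by classes inflated from the coordinate quotients $\bF_p^2$. There is a $d$ such that every function $\bF_p^2 \times \bF_p^2 \to C$ has degree $\le d$, because the augmentation ideal of $(\bZ/|C|)[\bF_p^4]$ is nilpotent. Thus every extension is defined by an element $x$ of the group $P(V)$ of normalized $2$-cocycles $V \times V \to C$ of degree $\le d$, and $P$ is a polynomial functor.

The extension $G_x$ has underlying set $C \times V$, and a morphism of tensors induces a homomorphism of extensions. The terms $\bk[G_x^j]$ of the bar complex are finite sums of copies of $F_j$. So $\mathrm{H}_i(G_x,\bk)$ is a linear invariant, and Theorem~\ref{thm:bounded}(a) applies.
\end{proof}

\subsection{Permutation modules}

Let $U$ be an $\bF_q$-vector space with a compatible family of elements $x_W \in P(W)$, one for each finite dimensional $W \subset U$. Let $G$ be the automorphism group of this structure. We say that $U$ is {\bf homogeneous} if every isomorphism between two of the tensors $(W,x_W)$ extends to an element of $G$. An example is the countable vector space with a generic $d$-linear form. Chain conditions for permutation modules of such groups have been studied since the work of Camina and Evans \cite{CE}.

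\begin{proposition}
If $U$ is homogeneous, then $\bk[U^m]$ is a noetherian $\bk[G]$-module for every $m$.
\end{proposition}

\begin{proof}
Given a submodule $E$, let $M_E$ be the $\cI_P$-submodule of $F_m$ generated by the spaces $E \cap \bk[W^m] \subset F_m(W,x_W)$. By homogeneity, $M_E(W,x_W)=E \cap \bk[W^m]$. Hence $E \mapsto M_E$ is strictly increasing, and the result follows as $F_m$ is noetherian.
\end{proof}

\section{Additional comments} \label{s:comments}

\subsection{Proof of Theorem~\ref{thm:infinite}}

We adapt the proof of Proposition~\ref{prop:embed}. In place of Proposition~\ref{prop:adjust} we use the following theorem of Ananyan and Hochster \cite[Theorem~A]{AH}. Given $c$ and $d$, there is an $s$ such that any $c$ homogeneous polynomials over $K$ of positive degrees $\le d$ form a regular sequence, provided that no non-trivial homogeneous linear combination of them is a sum of $s$ or fewer products of homogeneous polynomials of positive degree. Recall also that a homogeneous regular sequence defines a surjective map to affine space.

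Suppose $Z_1 \supsetneq Z_2 \supsetneq \cdots$ is a chain of closed families, and choose $x_i \in Z_i(\sigma_i) \setminus Z_{i+1}(\sigma_i)$. Define $N$, $\Omega$, and $\bV$ as in \S\ref{s:thms}, with $K$ in place of $R$. Then $\bV$ is a vector space over the ultrapower $K^*$ of $K$. A \emph{form} now means a sequence of polynomials of bounded degree on the spaces $V_i^t$.

Let $C \subset K^*$ be finite. The relations among its elements form a finitely generated ideal, so for almost all $i$ the assignment $c \mapsto c^{(i)}$ defines a $K$-algebra homomorphism $\rho_i \colon K[C] \to K$. Say that a linear map $f \colon (K^*)^{n_i} \to \bV$ \emph{preserves} $\psi$ if the polynomial $f^*\psi$ has coefficients in $K[C]$ and $\rho_i(f^*\psi)=\psi^{(i)}$.

We claim that Proposition~\ref{prop:embed} holds with these definitions, for a suitable $C$ that is independent of $i$. This implies the theorem. Indeed, apply the claim to the forms $x=(x_i)$. Since $x_{i'} \in Z_{i+1}(\sigma_{i'})$ for all $i'>i$, the tuple $f^*x$ is a $K[C]$-point of $Z_{i+1}(\sigma_i)$. Applying $\rho_i$ gives $x_i \in Z_{i+1}(\sigma_i)$, a contradiction.

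We prove the claim by induction on the degree bound $e$. Put the constant terms of the given forms in $C$. Together with Lemma~\ref{lem:anchor}, this settles the case $e=0$. Let $e \ge 1$. For a map $f$ with columns $u_1,\ldots,u_s$, let $\phi_s(u_1,\ldots,u_s)$ list the coefficients, in the pullbacks of the given forms, of the monomials that involve all $s$ positions. Each entry of $\phi_s$ is homogeneous of positive degree in every $u_a$, and has total degree $\le e$. A \emph{small function} is a form of degree $\le e-1$ or a coordinate at a position in $\Omega$.

For $\beta \in \Omega^s$, let $D(\beta)$ be the space of formal $K^*$-linear combinations of the entries of $\phi_s$ whose restriction to $A_\beta$ is a polynomial in finitely many small functions. This space grows with $\beta$. So there are finitely many corners such that every $\beta$ dominates a corner $\alpha$ with $D(\alpha)=D(\beta)$. For each corner $\alpha$, choose entries of $\phi_s$ that form a basis modulo $D(\alpha)$, and call them \emph{free}. On $A_\alpha$, each remaining entry is a polynomial $\Gamma$ in the free entries and some small functions. These identities replace \eqref{eq:witness}.

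Next let $\beta$ and $\alpha$ be as above. We show that the free entries take all possible values on any non-empty fiber in $A_\beta$ of finitely many small functions. For $e=1$, this is linear algebra. For $e \ge 2$, start with the homogeneous components of positive degree of the small functions, restricted to $A_\beta$. Whenever a non-trivial homogeneous combination of them is a finite sum of products, replace one of its terms by the factors. This process terminates, and yields homogeneous forms $g_1,\ldots,g_c$ of degrees $<e$ that determine the small functions and admit no such combination. The free entries have degree $e$, and by the definition of $D(\beta)$ they admit no such combination either. By the theorem quoted above, the $g_j$ and the free entries together form a regular sequence for almost all $i$. They therefore define a surjective map, which proves our assertion.

Now apply the inductive hypothesis to the forms $\Theta$ of degree $\le e-1$ that occur in the identities $\Gamma$, after enlarging $\Omega_0$ as in Step~2. Add the coefficients of the $\Gamma$'s to $C$. Treat the sets $J$ as in Step~4, holding fixed the pivot coordinates, the coefficients of $f^*\theta$ for $\theta \in \Theta$, and the values $\phi_{|J'|}(u_{J'})$ for $J' \not\subset J$. All of these are small functions of $u_J$. We can thus make the free entries of $\phi_{|J|}(u_J)$ equal to those of $\phi^{(i)}_{|J|}(\epsilon_J)$, which lie in $K$. As in Step~3, the remaining entries of both are computed by the identities $\Gamma$. Hence $\phi_{|J|}(u_J)$ has entries in $K[C]$, and $\rho_i$ carries it to $\phi^{(i)}_{|J|}(\epsilon_J)$. So the corrected map preserves the given forms. \qed

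\subsection{The number of equations}

The topological results of \cite{ESS1} extend to ideals generated in bounded degree by arbitrarily many elements. Theorem~\ref{thm:bounded} does not. For $n \ge 3$, let $X \subset \bF_q^n$ be the union of the coordinate axes and the line spanned by $(1,\ldots,1)$. It is cut out by the quadrics $z_az_b-z_cz_e$ with $a \ne b$ and $c \ne e$. The function that vanishes on the axes and sends $(t,\ldots,t)$ to $t$ extends to a linear function on each proper subspace, but not on $\bF_q^n$. Thus the bound in Proposition~\ref{prop:extend} must depend on $r$, just as in Stillman's conjecture.

\subsection{Twisted commutative algebras} \label{ss:tca}

Over an infinite field, the counterpart of $\cO_P$ is the twisted commutative algebra of regular functions on $P$. Its noetherianity in characteristic~$0$ is a central open problem (see \cite{CDS}), with a positive answer in some cases of low degree, such as those in \cite{NSS}. In characteristic~$2$ the answer can be negative \cite{Ga}. Theorem~\ref{thm:noeth} shows that no such failure occurs once the field equations are imposed. Our proof uses that the modules $F_m$ have bases indexed by points, and it gives no control of nilpotent structure. For twisted commutative algebras it therefore yields only the topological statement of Theorem~\ref{thm:infinite}.

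\begin{remark}
The bounds in Theorem~\ref{thm:bounded} are not effective, and they may depend on $q$. It would be interesting to know whether the bound in Proposition~\ref{prop:extend} can be taken independent of $q$.
\end{remark}

\begin{thebibliography}{ESS2}

\bibitem[AH]{AH} T.~Ananyan, M.~Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309.

\bibitem[BDR]{BDR} A.~Blatter, J.~Draisma, F.~Rupniewski, \emph{A tensor restriction theorem over finite fields}, arXiv:2211.12319.

\bibitem[CE]{CE} A.~R. Camina, D.~M. Evans, \emph{Some cyclic permutation modules}, Quart. J. Math. Oxford \textbf{42} (1991).

\bibitem[CDS]{CDS} C.~H. Chiu, A.~Danelon, A.~Snowden, \emph{The singular locus of a $\mathbf{GL}$-variety}, arXiv:2605.30726.

\bibitem[Dr]{Dr} J.~Draisma, \emph{Topological noetherianity of polynomial functors}, J. Amer. Math. Soc. \textbf{32} (2019).

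\bibitem[ESS1]{ESS1} D.~Erman, S.~V Sam, A.~Snowden, \emph{Generalizations of Stillman's conjecture via twisted commutative algebra}, arXiv:1804.09807.

\bibitem[ESS2]{ESS2} D.~Erman, S.~V Sam, A.~Snowden, \emph{Big polynomial rings and Stillman's conjecture}, Invent. Math. \textbf{218} (2019).

\bibitem[Ga]{Ga} K.~Ganapathy, \emph{Non-noetherian $\mathbf{GL}$-algebras in characteristic two}, arXiv:2408.04630.

\bibitem[GT]{GT} B.~Green, T.~Tao, \emph{The distribution of polynomials over finite fields, with applications to the Gowers norms}, Contrib. Discrete Math. \textbf{4} (2009).

\bibitem[Hi]{Hi} G.~Higman, \emph{Ordering by divisibility in abstract algebras}, Proc. London Math. Soc. (3) \textbf{2} (1952), 326--336.

\bibitem[KL]{KL} T.~Kaufman, S.~Lovett, \emph{Worst case to average case reductions for polynomials}, Proc. 49th IEEE Symposium on Foundations of Computer Science (2008).

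\bibitem[KZ]{KZ} D.~Kazhdan, T.~Ziegler, \emph{Properties of high rank subvarieties of affine spaces}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[NSS]{NSS} R.~Nagpal, S.~V Sam, A.~Snowden, \emph{Noetherianity of some degree two twisted commutative algebras}, arXiv:1501.06925.

\bibitem[PS]{PS} A.~Putman, S.~V Sam, \emph{Representation stability and finite linear groups}, Duke Math. J. \textbf{166} (2017).

\bibitem[SS]{SS} S.~V Sam, A.~Snowden, \emph{Gr\"obner methods for representations of combinatorial categories}, J. Amer. Math. Soc. \textbf{30} (2017).

\end{thebibliography}

\end{document}
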